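\documentclass[11pt, a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[british]{babel}
\usepackage{tikz}
\usepackage{hyperref}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{defin}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ex}{\mathrm{ex}}

\title{The unavoidable sets of cycle lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Which sets $A$ of integers have the property that every graph of sufficiently large constant average degree contains a cycle with length in $A$? Questions of this kind go back to Erd\H{o}s. We give the complete answer: the even elements of $A$ must form an infinite sequence $\sigma_1<\sigma_2<\cdots$ with $\sigma_{i+1}\le 2^{O(\sigma_i)}$, and this is enough. The reason is that a graph of large average degree $d$ has, for some $t$, cycles of all even lengths between $t$ and $d^{\Omega(t)}$. This is optimal up to the implied constant and sharpens a theorem of Liu and Montgomery. The proof is elementary and uses no expanders.
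\end{abstract}

\section{Introduction}\label{sec-intro}

A graph whose average degree is a large constant can have arbitrarily large girth, so there is no single cycle that it has to contain. It may still have to contain a member of a given infinite family, and much work has gone into deciding which families of cycles are forced in this way. One can prescribe how several cycles sit together. Bollob\'as~\cite{Bol78} and Chen, Erd\H{o}s and Staton~\cite{CES} found edge-disjoint nested cycles, and Gil Fern\'andez, Kim, Kim and Liu~\cite{GKKL} found two nested cycles without geometric crossings. The latter result was recently extended to any fixed number of cycles by Ai, Gutin and Hao~\cite{AGH}; see also Dragani\'c~\cite{Dra}.

Here we treat the most basic constraint, which is the length of one cycle. Call a set $A\subseteq\{3,4,\dots\}$ \emph{unavoidable} if there is a constant $d$ such that every graph with average degree at least $d$ has a cycle with length in $A$. Complete bipartite graphs show that odd lengths alone are never enough. Bollob\'as~\cite{Bol77} proved in 1977 that every infinite arithmetic progression containing an even number is unavoidable. Erd\H{o}s asked whether an unavoidable set can have density zero, and asked in particular about the powers of two (see~\cite{LM} for the history). Verstra\"ete~\cite{Ver05} showed non-constructively that such a set exists. Sudakov and Verstra\"ete~\cite{SV} proved that for many sparse sequences, the powers of two among them, average degree $e^{O(\log^*n)}$ suffices in an $n$-vertex graph.

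The strongest result we know of is due to Liu and Montgomery~\cite{LM}. Using sublinear expanders, they proved that a graph of large average degree $d$ has cycles of all even lengths in $[\log^8L,L]$ for some $L\ge d/(10\log^{12}d)$. They deduced that an infinite increasing sequence of even numbers with $\sigma_{i+1}\le\exp(\sigma_i^{1/10})$ is unavoidable. On the other hand, the graphs of large girth constructed by Erd\H{o}s~\cite{Erd59} have all their cycle lengths in an interval $[g,d^{O(g)}]$. We show that every graph fills an interval of this shape.

\begin{theorem}\label{thm-main}
There is a constant $C$ such that the following holds for all real $K\ge2$. Every graph with average degree at least $K^C$ contains, for some integer $t\ge4$, a cycle of every even length in $[t,K^t]$.
\end{theorem}

This determines the unavoidable sets.

\begin{cor}\label{cor-char}
A set $A$ is unavoidable if and only if its even elements form an infinite sequence $\sigma_1<\sigma_2<\cdots$ and there is a constant $K$ with $\sigma_{i+1}\le K^{\sigma_i}$ for all $i$.
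\end{cor}

For example, the tower sequence $4,16,2^{16},2^{2^{16}},\dots$ is unavoidable, while $4,4!,(4!)!,\dots$ is not. More generally, we obtain the extremal density of an arbitrary family of cycles up to a polynomial. Write $\ex(n,A)$ for the largest number of edges in an $n$-vertex graph with no cycle length in $A$. List the even elements of $A$ as $\sigma_1<\sigma_2<\cdots$, append $\infty$ if this list is finite, put $\sigma_0=2$, and let
$$\Gamma(n,A)=\max_{i\ge0,\ \sigma_i<\infty}\ \min\{n,\sigma_{i+1}\}^{1/\sigma_i}.$$

\begin{cor}\label{cor-turan}
There is a constant $C'$ such that, for every $A\subseteq\{3,4,\dots\}$ and every $n\ge2$,
$$\frac{\Gamma(n,A)}{100}\le\frac{\ex(n,A)}{n}\le\big(2\,\Gamma(n,A)\big)^{C'}.$$
\end{cor}

When $A=\{2k\}$, the upper bound is $k^{O(1)}n^{O(1/k)}$, a rough form of the Bondy--Simonovits theorem~\cite{BS}. We can also improve both parameters in the theorem of Liu and Montgomery at once. Cliques show that the bound on $L$ below has the right order.

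\begin{theorem}\label{thm-linear}
There are $c',d'>0$ such that every graph with average degree at least $d\ge d'$ contains, for some $L\ge c'd$, a cycle of every even length in $[\log L,L]$.
\end{theorem}

Sublinear expanders, the main tool of~\cite{GKKL,LM} and of much of this area (see~\cite{Mon}), connect sets by paths of polylogarithmic length. That is too long for our purpose. We count instead the minimal paths that fail to be shortest paths. Each of them forms a cycle with the shortest path between its ends, and we call this cycle a \emph{lens} (Definition~\ref{def-lens}). A short percolation argument finds a scale at which lenses are plentiful. In an almost regular graph we can then glue lenses into a long strip, and control the length of its boundary by choosing how far consecutive lenses overlap. This yields one residue class modulo $4$. A separate argument, which passes to a subdivided graph, both supplies the other even class and removes the regularity assumption.

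Some ingredients have a history. The paths that we count are locally shortest paths in the sense of Demetrescu and Italiano~\cite{DI}, who observed the disjointness property that makes a lens a cycle. Looking for the first length at which a system of paths misbehaves is in the spirit of the admissible paths of Conlon, Janzer and Lee~\cite{CJL}. Finding a subdivided graph in an unbalanced bipartite graph is a familiar step, used for instance in~\cite{KO,LM}.

We do not know whether constraints on length and on geometry can be imposed together.

\begin{question}
Let $A$ be unavoidable and let $k\ge2$. Does large constant average degree force $k$ nested cycles without geometric crossings, the innermost of which has its length in $A$?
\end{question}

\medskip

\noindent\textbf{Organisation}. Section~\ref{sec-prelim} collects some standard tools. In Section~\ref{sec-main} we derive all the results above from one lemma about graphs whose maximum degree is polynomial in their average degree. That lemma is proved with lenses in Section~\ref{sec-lens}.

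\section{Preliminaries}\label{sec-prelim}

\subsection{Notation}

All graphs are finite and simple, logarithms are natural, and $[m]=\{1,\dots,m\}$. A graph $G$ has $|G|$ vertices, $e(G)$ edges and average degree $d(G)$. The length of a path or cycle is its number of edges. We often use the fact that $G$ has a bipartite subgraph with average degree at least $d(G)/2$, and hence one with minimum degree at least $d(G)/4$. No attempt is made to optimise constants.

\subsection{Graphs of large girth}

The lower bounds come from the deletion argument of Erd\H{o}s~\cite{Erd59}.

\begin{lemma}\label{lem-girth}
For all integers $N,g\ge2$ there is a bipartite graph with $N$ vertices, at least $N^{1+1/g}/24$ edges and no cycle of length at most $g$.
\end{lemma}

\begin{proof}
Take the binomial random graph with edge probability $p=N^{1/g-1}/2$. In expectation it has at least $N^{1+1/g}/8$ edges and at most $\sum_{k=3}^g(Np)^k/6\le N/24$ cycles of length at most $g$. Remove an edge from each of these cycles and pass to a maximum cut.
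\end{proof}

A similar argument regularises a graph whose maximum degree is not too large.

\begin{lemma}\label{lem-regular}
Let $d$ be sufficiently large and let $\Delta=d^{1/4000}$. Every graph with average degree at least $d$ and maximum degree at most $d^{100}$ has a subgraph $H$ with girth greater than $2000$, maximum degree at most $\Delta$ and $d(H)\ge\Delta^{0.9995}$.
\end{lemma}

\begin{proof}
Pass to a bipartite subgraph with minimum degree at least $D=d/4$. Split each side into $M\le200\log d$ classes, some possibly empty, so that the degrees in a class lie in an interval of the form $(x/2,x]$. Write $\mathrm{vol}(X)$ for the sum of the degrees in $X$. Summed over all pairs of classes $X,Y$ on opposite sides, the quantities $e(X,Y)$ and $(\mathrm{vol}(X)+\mathrm{vol}(Y))/(2M)$ have the same total. So for some pair the first is positive and at least the second. Let the degrees in $X$ and $Y$ lie in $(\alpha/2,\alpha]$ and $(\beta/2,\beta]$ respectively. Then $\alpha,\beta\ge D$, and
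$$e(X,Y)\ge\frac{S}{4M},\qquad\text{where } S=\alpha|X|+\beta|Y|.$$

Independently, keep each vertex of $X$ with probability $D/\beta$, each vertex of $Y$ with probability $D/\alpha$, and each edge between kept vertices with probability $p=\Delta/(8D)$. The expected number of vertices kept is $\nu=SD/(\alpha\beta)$. Given that an edge is kept, each of its ends has at most $pD=\Delta/8$ further edges in expectation. By Markov's inequality, both ends then have degree at most $\Delta$ with probability at least $1/2$. The expected number of kept edges with this property is therefore at least
$$\frac{S}{4M}\cdot\frac{pD^2}{2\alpha\beta}=\frac{\nu\Delta}{64M}.$$
There are at most $|Y|\beta^j\alpha^{j-1}\le S(\alpha\beta)^{j-1}$ cycles of length $2j$ between $X$ and $Y$, and each is kept with probability $(pD)^{2j}/(\alpha\beta)^j$. Thus the expected number of kept cycles of length at most $2000$ is at most $1000\nu\Delta^{2000}/D\le\nu$.

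Obtain $H$ by deleting all edges at vertices of degree greater than $\Delta$ and one edge from each short cycle. As $d$ is large, $\mathbb{E}\,e(H)\ge\nu(\Delta/(64M)-1)>\Delta^{0.9995}\,\mathbb{E}|H|$, so some outcome is as required.
\end{proof}

\subsection{Sumsets}

We use Kneser's theorem~\cite{Kne} for several summands; see~\cite[Chapter 4]{Nat}.

\begin{theorem}\label{thm-kneser}
Let $A_1,\dots,A_k$ be non-empty subsets of a finite abelian group, let $S=A_1+\dots+A_k$, and let $U=\{u:S+u=S\}$. Then $|S|\ge\sum_{h=1}^k|A_h+U|-(k-1)|U|$.
\end{theorem}

\begin{lemma}\label{lem-sumset}
Let $T\ge100$ and $1\le w\le21T$ be integers, and let $I_1,\dots,I_{100}\subseteq[T]$ each have size at least $0.45T$. Then there is $r\in\{0,1\}$ such that every integer with the parity of $r$ is congruent modulo $w$ to an element of $I_1+\dots+I_{100}$.
\end{lemma}

\begin{proof}
Let $U$ be the stabiliser of the sumset in $\bZ_w$ and let $m$ be its index. The sumset contains a coset of $U$, so it suffices to show that $m\le2$. Suppose that $m\ge3$, and let $n_h$ be the number of residue classes modulo $m$ that meet $I_h$. Each class has at most $\lceil T/m\rceil$ elements in $[T]$, which is less than $0.45T$ and at most $22T/m$. Hence $n_h\ge\max\{2,m/50\}$, and so $n_h-1\ge m/100$. Dividing the inequality of Theorem~\ref{thm-kneser} by $|U|$ gives $m\ge1+\sum_h(n_h-1)\ge1+m$, which is absurd.
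\end{proof}

\section{Proof of Theorem~\ref{thm-main} and its consequences}\label{sec-main}

Our induction needs the cycles to have a few edges in common.

\begin{defin}
A graph is \emph{$(a,b)$-rich} if it has a set $F$ of six edges such that, for every even $\sigma\in[a,b]$, some cycle of length $\sigma$ contains $F$. It is \emph{$(a,b)$-half-rich} if it has a set $F$ of six edges for which this holds for all $\sigma\in[a,b]$ in some fixed residue class modulo $4$.
\end{defin}

Note that rich graphs are half-rich. We prove the following statement, which gives Theorem~\ref{thm-main} with $C=\max\{1/c,\log_2d_0\}$.

\begin{theorem}\label{thm-rich}
There are $c,d_0>0$ such that every graph with average degree at least $d\ge d_0$ is $(t,d^{ct})$-rich for some integer $t\ge6$.
\end{theorem}

The main work is in the next lemma, whose proof is given in Section~\ref{sec-lens}.

\begin{lemma}\label{lem-main}
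There are $c_1,d_1>0$ such that every graph with average degree at least $d\ge d_1$ and maximum degree at most $d^{100}$ is $(t,d^{c_1t})$-half-rich for some integer $t\ge6$.
\end{lemma}

\subsection{Correcting the residue}

If $G$ contains the graph obtained by subdividing every edge of $G'$ once, then cycles of $G'$ give cycles of twice the length in $G$. We choose $G'$ so that each of its edges can also be traversed by detours of the other even residue modulo $4$. It is essential that these detours are not much longer than the shortest cycle of $G'$ through that edge.

\begin{lemma}\label{lem-subdiv}
Let $k\ge1000$ be an integer and let $G$ be a bipartite graph with non-empty sides $X,Y$, in which every vertex of $X$ has degree at least $k$. Then either $G$ is $(8,k/50)$-rich, or there is a graph $G'$ on the vertex set $Y$ such that
\begin{itemize}\itemsep=0pt
\item[(i)] $e(G')\ge10^{-8}|X|$, and no vertex has larger degree in $G'$ than in $G$;
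\item[(ii)] if $G'$ is $(t,L)$-half-rich, where $t\ge6$ is an integer and $L\ge t+3$, then $G$ is $(20t,L)$-rich.
\end{itemize}
\end{lemma}

\begin{proof}
To as many vertices $x\in X$ as possible, assign a set $W_x$ of five neighbours of $x$, in such a way that the sets assigned to different vertices share at most one element.

Suppose first that some $x\in X$ has no set assigned, and let $N$ consist of $k$ neighbours of $x$. Every five vertices of $N$ include a pair lying in some $W_{x'}$. By Tur\'an's theorem, $N$ contains at least $k(k-4)/8$ such pairs. From each $W_{x'}$ with $|W_{x'}\cap N|\ge2$ select one pair inside $N$. This gives a graph on $N$ with at least $k(k-4)/80$ edges. It has a subgraph of minimum degree at least $k/100$, and hence a path $y_1\dots y_p$ with $p\ge k/100$. Let $x_i$ be the vertex for which $y_iy_{i+1}$ was selected. For $4\le j\le p$, the cycle $xy_1x_1y_2\dots x_{j-1}y_j$ of $G$ has length $2j$ and contains the six edges of $y_1x_1y_2x_2y_3x_3y_4$. So $G$ is $(8,k/50)$-rich.

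Now suppose that $W_x$ is defined for all $x\in X$. Give every vertex of $G$ a uniformly random colour from $\{0,1,\dots,7\}$, and for each $x$ choose a uniformly random pair $e_x\subseteq W_x$, all choices being independent. For a pair $f\subseteq W_x$ and $0\le i\le6$, let $\rho_i(x,f)$ be the least length of a path in $G$ between the two vertices of $f$ whose internal vertices all have colour $i$ and lie outside $W_x\cup\{x\}$. Put $\rho_i(x,f)=\infty$ if there is no such path. Call $x$ \emph{good} if
\begin{itemize}\itemsep=0pt
\item[(a)] $x$ and both vertices of $e_x$ have colour $0$, and the three vertices of $W_x\setminus e_x$ have colour $7$;
\item[(b)] $\rho_0(x,e_x)\ge\rho_i(x,f)$ for all $70$ choices of $(i,f)$.
\end{itemize}
By the symmetry between the colours and the uniform choice of $e_x$, condition (b) has probability at least $1/70$. It does not involve the colours on $W_x\cup\{x\}$, so $x$ is good with probability at least $8^{-6}/70>10^{-8}$. Fix an outcome with at least $10^{-8}|X|$ good vertices, and let $G'$ have the edges $e_x$ with $x$ good. These edges are distinct, so (i) holds. Replacing each edge $e_x=uv$ by $uxv$, we lift every cycle of $G'$ to a cycle of $G$ of twice the length, all of whose vertices have colour $0$.

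To prove (ii), let the edge set $F$ and the class $r\bmod4$ witness that $G'$ is $(t,L)$-half-rich. Take three edges $e_{x_i}=u_iv_i$ of $F$, $i\in[3]$, and choose distinct vertices $w_i\in W_{x_i}\setminus e_{x_i}$. The edge $e_{x_i}$ lies on a cycle of $G'$ of length at most $t+3$. Its lift shows that $\rho_0(x_i,e_{x_i})\le2(t+3)$. By (b), there are a $u_i$--$w_i$ path $R_i$ with interior of colour $2i-1$ and a $w_i$--$v_i$ path $R_i'$ with interior of colour $2i$, each of length at most $2(t+3)$. Their lengths $\alpha,\beta$ are even. The three paths
$$u_iR_iw_ix_iv_i,\qquad u_ix_iw_iR_i'v_i,\qquad u_iR_iw_iR_i'v_i$$
have lengths $\alpha+2$, $\beta+2$ and $\alpha+\beta$, and at least one of these numbers is divisible by $4$. Let $Q_i$ be such a path. Using $Q_i$ in place of $u_ix_iv_i$ adds a length $z_i\equiv2\pmod4$, with $0<z_i\le4(t+3)$.

The colours guarantee that any subset of these three replacements turns the lift of a cycle through $F$ into another cycle of $G$. As $z_i\equiv\pm2\pmod8$, the subset sums of $z_1,z_2,z_3$ cover all even classes modulo $8$. Given an even $\sigma\in[20t,L]$, choose a subset sum $z$ with $\sigma-z\equiv2r\pmod8$. Then $(\sigma-z)/2$ is congruent to $r$ modulo $4$ and lies between $4t-18\ge t$ and $L$. Lift a cycle of this length through $F$ and make the chosen replacements. The resulting cycle has length $\sigma$, and it contains the six edges lifted from the other three edges of $F$.
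\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-rich}]
Let $c=\min\{c_1/80,1/20\}$ and let $d_0$ be sufficiently large. We use induction on $|G|$, for all $d\ge d_0$ simultaneously. Pass to a bipartite subgraph with minimum degree at least $d/4$ and sides $X,Y$, where $|X|\ge|Y|$. Put $k=\lfloor d/8\rfloor$ and delete edges until all vertices of $X$ have degree exactly $2k$. Let $Y_1\subseteq Y$ be the set of vertices whose degree now exceeds $d^{22}$, so that $|Y_1|\le|X|/d^{21}$.

\medskip

\noindent\textsf{Case 1:} At least half of the vertices of $X$ have at least $k$ neighbours in $Y_1$. Apply Lemma~\ref{lem-subdiv} to the graph between these vertices and $Y_1$. Its first outcome suffices, as $k/50\ge d^{8c}$. Otherwise we get a graph $G'$ with fewer vertices than $G$ and with $d(G')\ge10^{-8}d^{21}\ge d^{20}$. By induction, $G'$ is $(t,d^{20ct})$-rich for some $t\ge6$. So $G$ is $(20t,d^{c\cdot20t})$-rich, as required.

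\medskip

\noindent\textsf{Case 2:} At least half of the vertices of $X$ have at least $k$ neighbours in $Y\setminus Y_1$. Let $Y_2$ contain each vertex of $Y\setminus Y_1$ independently with probability $d^{-1/2}$. Let $X_2\subseteq X$ be the set of vertices with at least $k'=\lfloor\sqrt d/20\rfloor$ neighbours in $Y_2$. By Chebyshev's inequality, a vertex with at least $k$ neighbours in $Y\setminus Y_1$ lies in $X_2$ with probability at least $9/10$. Two applications of Markov's inequality give an outcome with $|X_2|\ge|X|/4$ and $|Y_2|\le4|X|/\sqrt d$.

Apply Lemma~\ref{lem-subdiv} to the graph between $X_2$ and $Y_2$. The first outcome again suffices, as $k'/50\ge d^{8c}$. Otherwise we get $G'$ with $d(G')\ge10^{-8}\sqrt d/8\ge d^{1/4}$ and maximum degree at most $d^{22}$. By Lemma~\ref{lem-main}, applied with $d^{1/4}$ in place of $d$, the graph $G'$ is $(t,d^{c_1t/4})$-half-rich for some $t\ge6$. So $G$ is $(20t,d^{c_1t/4})$-rich, and $c_1t/4\ge c\cdot20t$.
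\end{proof}

\subsection{Forbidding a set of lengths}

\begin{proof}[Proof of Corollaries~\ref{cor-char} and~\ref{cor-turan}]
Write $\Gamma=\Gamma(n,A)$. Let $G$ have $n$ vertices and no cycle length in $A$. Suppose that $d(G)=K^C$ with $K\ge2$, and take $t$ from Theorem~\ref{thm-main}. Let $i\ge0$ be maximal with $\sigma_i<t$. Then $\sigma_{i+1}>K^t$, and $n\ge K^t-2\ge K^{t/2}$. Hence $\Gamma\ge K^{1/2}$. It follows that in all cases $d(G)\le\max\{2^C,\Gamma^{2C}\}$, which gives the upper bound in Corollary~\ref{cor-turan}.

For the lower bound, let $i$ attain the maximum defining $\Gamma$, and put $N=\min\{n,\sigma_{i+1}-1\}$. Take $\lfloor n/N\rfloor$ disjoint copies of the graph from Lemma~\ref{lem-girth} with $g=\sigma_i$, and add isolated vertices to reach order $n$. Every cycle has an even length strictly between $\sigma_i$ and $\sigma_{i+1}$, and the number of edges is at least $nN^{1/\sigma_i}/48\ge n\Gamma/100$.

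Thus $A$ is unavoidable precisely when $\Gamma(n,A)$ is bounded as $n\to\infty$. This is the condition in Corollary~\ref{cor-char}.
\end{proof}

\subsection{Reaching length linear in the degree}

If Theorem~\ref{thm-main} only ever produces short intervals, then we can find many disjoint copies of them and add them together.

\begin{proof}[Proof of Theorem~\ref{thm-linear}]
Let $D=e^{100C}$, where $C$ is the constant of Theorem~\ref{thm-main}. Let $d$ be large, and put $\tau=\lceil(\log d)/100\rceil$ and $m=\lfloor d/(16D)\rfloor$. Pass to a bipartite subgraph $G$ with $d(G)\ge d/2$.

An \emph{adjuster of order $t$} at an edge $e$, where $t\in[\tau]$, is a collection of cycles through $e$ of lengths $2t+2,2t+4,\dots,4t+2$. It has at most $12\tau^2$ vertices. By Theorem~\ref{thm-main}, a subgraph of $G$ with average degree at least $D$ has all even cycle lengths in some interval $[t,e^{100t}]$, and by Theorem~\ref{thm-rich} these cycles may be taken through a common edge. If $t\ge\tau$, we are done with $L=e^{100t}\ge d$. So we may assume that every such subgraph contains an adjuster.

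\begin{claim}\label{cl-sample}
Let $E$ contain at least half of the edges of $G$, and for each $e\in E$ let $S_e$ be a set of at most $m$ vertices disjoint from $e$. Then there is an adjuster with all its edges in $E$ that avoids $S_e$ for each of its edges $e$.
\end{claim}

\begin{poc}
Select each vertex independently with probability $p=1/(2m)$. Keep $e\in E$ if both its ends are selected and no vertex of $S_e$ is. This has probability at least $p^2/2$. Comparing the expected numbers of kept edges and selected vertices, we find an outcome with average degree at least $pd/8\ge D$. It contains an adjuster.
\end{poc}

Call an edge $e$ \emph{flexible} if $G-S$ has an adjuster at $e$ for every set $S$ of at most $m$ vertices disjoint from $e$. By the claim, more than half of the edges are flexible. Starting from the graph of flexible edges, repeatedly delete an edge $e$ for which some set $S_e$ of at most $m$ vertices, disjoint from $e$, meets every remaining cycle of length at most $2\tau+2$ through $e$. If all edges were deleted, the claim would give a cycle of length at most $2\tau+2$ avoiding $S_e$ for each of its edges $e$. This is impossible for the edge of that cycle which was deleted first. So a non-empty graph $G^*$ remains.

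In $G^*$ we can therefore lengthen a cycle by an even number between $2$ and $2\tau$, by replacing any prescribed edge with a path that avoids up to $m$ prescribed other vertices. Use this to build a cycle in $G^*$ with length in $[2\tau,4\tau]$. Attach adjusters at distinct edges of this cycle, each meeting the previously used vertices only in the ends of its edge, until the sum $s$ of their orders first reaches $\tau$. Then $s\le2\tau$, and we have used at most $\tau$ adjusters, on at most $12\tau^3\le m/2$ vertices. Together they can add any even number in $[2s,4s]$ to the length.

Given an even $\sigma\in[12\tau,m/2]$, keep lengthening the cycle at edges that carry no adjuster, avoiding the adjusters, and stop as soon as its length is at least $\sigma-4s$. The length is then at most $\sigma-4s+2\tau\le\sigma-2s$, so the adjusters can bring it to exactly $\sigma$. As $12\tau\le\log(m/2)$ for large $d$, we may take $L=m/2$.
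\end{proof}

\section{Through the lens}\label{sec-lens}

It remains to prove Lemma~\ref{lem-main}. We first find a length $t$ for which the number of lenses is close to the number of all walks of length $t$. Such a family is so large that its members overlap in many different ways, and a small set of vertices cannot block them. We then glue lenses end to end. A long run of steps of fixed size brings the length of the boundary close to the target, and a hundred further steps make it exact.

Throughout the section, $d$ is large, $H$ and $\Delta=d^{1/4000}$ are given by Lemma~\ref{lem-regular}, and $n=|H|$.

\subsection{Finding many lenses}

Order the edges of $H$ and give the $j$th edge weight $1+2^{-j}$, for $j\ge1$. Two vertices in the same component are joined by a unique path of minimum weight, which we call a \emph{geodesic}. A geodesic has the least possible length among paths with its ends, and all its subpaths are geodesics.

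Call a path $P$ from $a$ to $b$ \emph{critical} if it is not a geodesic but both $P-a$ and $P-b$ are. Its length $t$ is at least $2$. Let $R$ be the geodesic from $a$ to $b$. If $P$ and $R$ shared an internal vertex $z$, they would agree from $a$ to $z$ and from $z$ to $b$, and so they would be equal. Hence $P\cup R$ is a cycle. As $P-b$ is a geodesic, the length of $R$ lies between $t-2$ and $t$.

\begin{defin}\label{def-lens}
A \emph{lens} is a pair $\lambda=(P,R)$, where $P$ is a critical path directed from $a$ to $b$ and $R$ is the geodesic directed from $a$ to $b$. We call $a$ its \emph{start}, $b$ its \emph{end}, and $P$ and $R$ its \emph{upper} and \emph{lower rails}. The vertex reached after $m$ edges of a rail is at \emph{position} $m$ on that rail. We identify $\lambda$ with the cycle $P\cup R$ when convenient. Reversing both rails gives a lens $\lambda^{-1}$, and for a family $\cF$ we write $\cF^{-1}=\{\lambda^{-1}:\lambda\in\cF\}$.
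\end{defin}

\begin{lemma}\label{lem-count}
For some $t$, the graph $H$ has at least $n(d(H)/8)^t$ critical paths of length $t$.
\end{lemma}

\begin{proof}
Let $m_t$ be the number of critical paths of length $t$. Keep each edge independently with probability $q=4/d(H)$, and then remove one edge from each surviving critical path. Every path that is not a geodesic has a critical subpath. So all the remaining paths are geodesics of $H$, and by uniqueness the remaining graph is a forest. Taking expectations,
$$2n-\sum_{t\ge2}m_tq^t=q\,e(H)-\sum_{t\ge2}m_tq^t\le n.$$
Hence $m_tq^t\ge2^{-t}n$ for some $t$.
\end{proof}

Fix such a $t$. The girth of $H$ gives $t>1000$. Among the lenses whose upper rail has length $t$, let $\ell\in\{2t-2,2t-1,2t\}$ be the most common total length, and let $\cL$ be the family of those with total length $\ell$. From now on, all lenses belong to $\cL=\cL^{-1}$. Put
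$$T=\lfloor t/10\rfloor,\qquad N=\Delta^{0.8t},\qquad M=n\Delta^{0.999t}.$$
Since $d(H)\ge\Delta^{0.9995}$ and $\Delta$ is large, we have
\begin{equation}\label{eq-size}
|\cL|\ge2^{20t}M.
\end{equation}

The uniqueness of geodesics gives two upper bounds that we use repeatedly.
\begin{itemize}\itemsep=0pt
\item[(L1)] At most $\Delta$ lenses have a given start and a given end.
\item[(L2)] At most $\Delta^{t-m+1}$ lenses have a given start and a given vertex at position $m$ on a specified rail.
\end{itemize}
Indeed, a lens is determined by its start, its end and the penultimate vertex of its upper rail, which gives (L1). In (L2), the remainder of the specified rail leaves at most $\Delta^{t-m}$ choices for the end, and we apply (L1).

\subsection{Gluing lenses}

For $s\in[T]$, say that two lenses with the same start \emph{$s$-fit} if the longest common initial segments of their upper rails and of their lower rails have lengths $i$ and $j$ respectively, where $i\ge1$, $j\ge0$ and $i+j=s$. This relation is symmetric, and no lens $s$-fits itself.

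\begin{figure}[h]
\centering
\begin{tikzpicture}[scale=1]
\coordinate (a) at (-5,0);
\coordinate (b) at (0,0);
\coordinate (c) at (5,0);
\coordinate (x) at (0,0.9);
\coordinate (y) at (0,-0.7);
\draw[thick] (a) .. controls (-4,1.5) and (-0.6,1.8) .. (x);
\draw[thick] (a) .. controls (-4,-1.4) and (-0.6,-1.6) .. (y);
\draw[thick] (c) .. controls (4,1.5) and (0.6,1.8) .. (x);
\draw[thick] (c) .. controls (4,-1.4) and (0.6,-1.6) .. (y);
\draw[thick,dashed] (x)--(y);
\foreach \p in {a,b,c,x,y} \fill (\p) circle (1.8pt);
\node[left] at (b) {$b$};
\node[right] at (c) {$b'$};
\node[right] at (0,0.45) {\small $i$};
\node[right] at (0,-0.35) {\small $j$};
\node at (-2.4,0) {$\lambda$};
\node at (2.4,0) {$\mu$};
\end{tikzpicture}
\caption{The lens $\mu$ fits $\lambda^{-1}$. Removing their common path (dashed) leaves a cycle.}\label{fig-glue}
\end{figure}

Let $F$ be a set of six edges, $Z$ a cycle of $H$ and $\lambda$ a lens with end $b$. We say that $(Z,\lambda)$ is \emph{$F$-open} if
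\begin{itemize}\itemsep=0pt
\item[(O1)] $Z$ contains $F$ and the last $T$ edges of both rails of $\lambda$, and none of these $2T$ edges is in $F$;
\item[(O2)] every vertex of $Z$ within distance $t/4$ of $b$ in $H$ lies on $\lambda$.
\end{itemize}

\begin{lemma}\label{lem-glue}
Suppose that $(Z,\lambda)$ is $F$-open and $|Z|\le\Delta^{t/50}$. Let $s\in[T]$, and let $\cF$ be a family of at least $N$ lenses, each of which $s$-fits $\lambda^{-1}$. Then there is an $F$-open pair $(Z',\mu)$ with $\mu\in\cF$ and $|Z'|=|Z|+\ell-2s$.
\end{lemma}

\begin{proof}
All members of $\cF$ start at the end $b$ of $\lambda$. By (L2), at most $2t|Z|\Delta^{3t/4+1}$ of them have a vertex of $Z$ at a position greater than $t/4$ on some rail. By (L1), at most $|Z|\Delta^{t/4+2}$ of them end within distance $t/4$ of $Z$. The sum of these bounds is less than $N$, so some $\mu\in\cF$ has neither property. Let $b'$ be its end.

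The two common initial segments of $\mu$ and $\lambda^{-1}$ form a path $Q$ of length $s\ge1$ through $b$, and $Q\subseteq Z$ by (O1); see Figure~\ref{fig-glue}. We claim that $\mu$ and $Z$ have no other common vertices. Let $z\ne b$ be a common vertex. By the choice of $\mu$, it is within distance $t/4$ of $b$, so it lies on $\lambda$ by (O2). It is not the end of $\mu$ or of $\lambda^{-1}$, as these are at distance at least $t-2$ from $b$. Therefore the rail of $\mu$ through $z$ and the rail of $\lambda^{-1}$ through $z$ both begin with the geodesic from $b$ to $z$. The two upper rails have the same first edge, and neither lower rail uses that edge. So the two rails through $z$ are both upper or both lower, and $z\in Q$, as claimed.

Deleting the edges and internal vertices of $Q$ from $Z\cup\mu$ thus leaves a cycle $Z'$ of length $|Z|+\ell-2s$. It contains $F$ by (O1), and it contains the last $T$ edges of both rails of $\mu$ because $2T\le t-2$. Finally, all vertices of $Z$ are at distance greater than $t/4$ from $b'$. This shows that none of these last edges is in $F$, and that (O2) holds for $(Z',\mu)$.
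\end{proof}

\subsection{Controlling the overlaps}

For the final steps we need many different overlaps to be available. We can only expect about half of the values in $[T]$, because the two rails may always branch at the same position. This is the source of the residue class in Lemma~\ref{lem-main}.

\begin{lemma}\label{lem-fine}
Every family $\cF$ with $|\cF|\ge M$ contains a lens $\lambda$ with the following property: for at least $0.45T$ values $s\in[T]$, the lens $\lambda$ $s$-fits at least $N$ members of $\cF$.
\end{lemma}

\begin{proof}
We construct $\cF\supseteq\cB_1\supseteq\dots\supseteq\cB_{T+1}$ and a set $I\subseteq[T]$. The members of $\cB_s$ will have a common start, and will agree on the first $i_s\ge1$ edges of the upper rail and the first $j_s\ge0$ edges of the lower rail, where $i_s+j_s=s$.

Choose the most common start and first upper edge to get $\cB_1$, with $|\cB_1|\ge\Delta^{0.999t-1}$. Given $\cB_s$, consider edge number $i_s+1$ of the upper rail and edge number $j_s+1$ of the lower rail. If at least a quarter of $\cB_s$ agree on one of these two edges, let these lenses form $\cB_{s+1}$. Otherwise put $s$ into $I$, and let $\cB_{s+1}$ consist of the lenses with the most common next upper edge, so that $|\cB_{s+1}|\ge|\cB_s|/\Delta$.

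Take any $\lambda\in\cB_{T+1}$. If $s\in I$, then at least half of $\cB_s$ differ from $\lambda$ in both of the next edges, and all of these $s$-fit $\lambda$. Their number is at least $\Delta^{0.999t-T}/2\ge N$.

It remains to bound $|I|$. The members of $\cB_{T+1}$ share a vertex at a position at least $T/2$ on one rail, so (L2) gives
$$4^{-T}\Delta^{0.999t-1-|I|}\le|\cB_{T+1}|\le\Delta^{t+1-T/2}.$$
As $T\ge100$, $t\le11T$ and $\Delta$ is large, we get $|I|\ge T/2-0.001t-2-T\log4/\log\Delta\ge0.45T$.
\end{proof}

For the long run of steps we need a family in which the same overlaps can be repeated indefinitely.

\begin{lemma}\label{lem-coarse}
For every family $\cF$ with $|\cF|\ge4^TM$ there are $s,s'\in[T]$ and a non-empty $\cG\subseteq\cF$ such that
\begin{itemize}\itemsep=0pt
\item[(i)] every $\lambda\in\cG$ $s$-fits at least $N$ members of $\cG$;
\item[(ii)] for every $\lambda\in\cG$, the lens $\lambda^{-1}$ $s'$-fits at least $N$ members of $\cG^{-1}$.
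\end{itemize}
\end{lemma}

\begin{proof}
Call a family \emph{$s$-sparse} if it can be ordered so that each member $s$-fits fewer than $N$ later members. This property passes to subfamilies.

Suppose that the lemma fails. Then, for any $s,s'\in[T]$, we can empty any subfamily of $\cF$ by repeatedly removing a lens that violates (i) or (ii) with respect to the remaining family. The lenses removed for violating (i) form an $s$-sparse family, and the reverses of the others form an $s'$-sparse family. One of these two parts contains at least half of the subfamily.

Start with $\cF$ and $s=s'=1$. Repeatedly pass to the larger part, increasing $s$ by one if it is the first part and $s'$ by one if it is the second. After at most $2T$ steps, one of $s,s'$ exceeds $T$. Reversing all lenses if necessary, we obtain a family $\cF'$ with $|\cF'|\ge M$ that is $s$-sparse for every $s\in[T]$. Hence at most $2TN|\cF'|$ ordered pairs in $\cF'$ $s$-fit for some $s$.

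On the other hand, by convexity, at least $|\cF'|^2/(n\Delta)\ge\Delta^{0.998t}|\cF'|$ ordered pairs in $\cF'$ have the same start and the same first upper edge. If such a pair does not $s$-fit for any $s\in[T]$, then its two lenses have the same vertex at position $\lceil T/2\rceil$ on one rail. By (L2), this accounts for at most $2\Delta^{t+1-T/2}|\cF'|\le\Delta^{0.96t}|\cF'|$ pairs. As $\Delta^{0.998t}-\Delta^{0.96t}>2TN$, we have a contradiction.
\end{proof}

\subsection{Building the cycles}

\begin{proof}[Proof of Lemma~\ref{lem-main}]
Put $\cL_0=\cL$. For $h=1,\dots,100$ in turn, we find a family $\cL_h$ with $|\cL_h|\ge2^{-T-1}|\cL_{h-1}|$ and a set $I_h\subseteq[T]$ with $|I_h|\ge0.45T$ such that
\begin{equation}\label{eq-layers}
\text{for all $\lambda\in\cL_h$ and $s\in I_h$, the lens $\lambda^{-1}$ $s$-fits at least $N$ members of $\cL_{h-1}$.}
\end{equation}
By~\eqref{eq-size}, each of these families will have size at least $2^{9t}M\ge4^TM$.

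Given $\cL_{h-1}$ and $\lambda\in\cL_{h-1}$, let $I(\lambda)$ be the set of all $s\in[T]$ for which $\lambda$ $s$-fits at least $N$ members of $\cL_{h-1}$. By Lemma~\ref{lem-fine}, fewer than $M\le|\cL_{h-1}|/2$ lenses have $|I(\lambda)|<0.45T$. Let $I_h$ be the most common value of $I(\lambda)$ among the others, and let $\cL_h=\{\lambda^{-1}:\lambda\in\cL_{h-1},\ I(\lambda)=I_h\}$. These have the required properties.

Apply Lemma~\ref{lem-coarse} to $\cL_{100}$ to obtain $s,s'$ and $\cG$. Put $w=\ell-s-s'$, so that $1\le w\le2t\le21T$. Fix $\lambda_0\in\cG$, and let $F$ consist of the first six edges of its upper rail.

\begin{claim}\label{cl-lengths}
Let $j\ge0$ be an integer, let $s_h\in I_h$ for each $h\in[100]$, and put
$$\sigma=101\ell+2wj-2\sum_{h=1}^{100}s_h.$$
If $\sigma\le\Delta^{t/50}$, then $H$ has a cycle of length $\sigma$ containing $F$.
\end{claim}

\begin{poc}
The pair $(\lambda_0,\lambda_0)$ is $F$-open, and its cycle has length $\ell$. We apply Lemma~\ref{lem-glue} repeatedly. Each application increases the length, so all the cycles that arise have length at most $\sigma$, and the size condition of the lemma always holds.

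Suppose that the current lens $\lambda$ is in $\cG$. By Lemma~\ref{lem-coarse}(ii), we can glue on some $\mu\in\cG^{-1}$ with overlap $s'$. As $\mu^{-1}\in\cG$, Lemma~\ref{lem-coarse}(i) then lets us glue on a lens of $\cG$ with overlap $s$. These two steps add $2w$ to the length, and we perform them $j$ times. The current lens then lies in $\cG\subseteq\cL_{100}$. Now, for $h=100,99,\dots,1$, use~\eqref{eq-layers} to glue on a lens of $\cL_{h-1}$ with overlap $s_h$, which adds $\ell-2s_h$. The final cycle has length $\sigma$ and contains $F$.
\end{poc}

Take $r$ from Lemma~\ref{lem-sumset}, applied to $I_1,\dots,I_{100}$ and $w$. Let $\sigma\in[202t,\Delta^{t/50}]$ be an integer with $\sigma\equiv101\ell-2r\pmod4$. Then $(101\ell-\sigma)/2$ is an integer with the parity of $r$, so there are $s_h\in I_h$ with
$$\sum_{h=1}^{100}s_h\equiv\frac{101\ell-\sigma}{2}\pmod w.$$
Hence $j=(\sigma-101\ell+2\sum_hs_h)/(2w)$ is an integer, and it is non-negative as $\sigma\ge202t\ge101\ell$. By Claim~\ref{cl-lengths}, some cycle of length $\sigma$ contains $F$.

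We have shown that $H$ is $(202t,\Delta^{t/50})$-half-rich. Since $\Delta=d^{1/4000}$, the lemma holds with $c_1=1/(202\cdot50\cdot4000)$.
\end{proof}

\end{document}
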